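\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ass}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Ly}{\mathcal{S}}
\newcommand{\Li}{\mathcal{S}_{\mathrm{int}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\en}{\mathfrak{e}}
\newcommand{\mo}{\mathfrak{p}}
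\newcommand{\emat}{\mathfrak{e}_{\mathrm{mat}}}
\newcommand{\pmat}{\mathfrak{p}_{\mathrm{mat}}}
\newcommand{\Lor}{\mathfrak{L}}
\newcommand{\Rad}{\mathfrak{R}}
\newcommand{\fu}{\mathsf{u}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\title{Effective Dynamics and Radiation Reaction\\ for Charged Solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the Lorentz force law and its Landau--Lifshitz correction from a Lorentz invariant field theory. The particle is a ground state of a nonlinear Maxwell--Klein--Gordon system, driven by an electromagnetic wave of amplitude $\eps$ and wavelength $\eps^{-1}$. The charge and the coupling constants stay fixed as $\eps\to0$. We prove that the particle survives for times of order $\eps^{-1}$, and we determine its position up to an error that is small compared with its size.
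\end{abstract}

\section{Introduction}\label{sec:intro}

In this paper we derive the equation of motion of a classical charged particle, including the reaction of its own radiation, from a relativistic field theory. The theory is the \emph{nonlinear Maxwell--Klein--Gordon system} on $\RR\times\RR^3$, which in the temporal gauge reads
\begin{equation}\label{eq:MKG}
\begin{aligned}
&\partial_t^2\phi-\nabla_A\cdot\nabla_A\phi+\big(1+h^2(1-\chi)^2\big)\phi=0,\\
&\partial_t^2\chi-\Delta\chi+\chi-h^2(1-\chi)|\phi|^2=0,\\
&\partial_tE^{\rm tot}=\curl B^{\rm tot}-gj,\qquad \dv E^{\rm tot}=g\rho .
\end{aligned}
\end{equation}
Here $\phi$ is a complex field, $\chi$ is a real field, $g,h>0$ are coupling constants, and
\begin{gather*}
\nabla_A=\nabla-\iu gA,\qquad E^{\rm tot}=-\partial_tA,\qquad B^{\rm tot}=\curl A,\\
\rho=-\IM(\bar\phi\,\partial_t\phi),\qquad j=\IM(\bar\phi\,\nabla_A\phi).
\end{gather*}
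The speed of light is one. The potential energy density of the matter fields is
\begin{equation}\label{eq:W}
W(\phi,\chi)=\tfrac12\big(1+h^2(1-\chi)^2\big)|\phi|^2+\tfrac12\chi^2 ,
\end{equation}
so small oscillations of $\phi$ have mass $\mu:=\sqrt{1+h^2}$. This is a gauged variant of the model of Friedberg, Lee and Sirlin \cite{FLS}. The neutral field $\chi$ supplies the attraction that holds the charge together against its Coulomb repulsion.

The number $N=\int\rho\dd x$ is conserved, and $q=gN$ is the electric charge. For suitable $N$ the energy has minimizers at fixed charge. These \emph{ground states} are our particles. Their energy, $m_*$, includes the energy of their Coulomb field.

We expose a ground state to a solution of the vacuum Maxwell equations of the form $\eps(\cE,\cB)(\eps t,\eps x)$. There are then two length scales: the size of the particle, of order one, and the wavelength, of order $\eps^{-1}$. Over a time of order $\eps^{-1}$ the wave changes the momentum of the particle by an amount of order one. In the slow variables $(\tau,\xi)=(\eps t,\eps x)$, classical electrodynamics predicts that the four-velocity $\fu$ obeys the \emph{Landau--Lifshitz equation} \cite[\S76]{LL}
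\begin{equation}\label{eq:LLcov}
m_*\frac{\mathrm d\fu}{\mathrm ds}=q\cF\fu+\eps\frac{q^2}{6\pi}\Big[\frac q{m_*}(\fu^\nu\partial_\nu\cF)\fu+\frac{q^2}{m_*^2}\big(\cF^2\fu-(\cF\fu\cdot\cF\fu)\fu\big)\Big].
\end{equation}
Here $s$ is proper time, the signature is $(-,+,+,+)$, and $\cF(\fu^0,\vec\fu)=(\cE\cdot\vec\fu,\ \fu^0\cE+\vec\fu\times\cB)$. The first term on the right is the Lorentz force. The second is the Abraham--Lorentz--Dirac force \cite{Dirac}, with the derivatives of $\fu$ eliminated by means of the first.

Our \emph{main result} says that this prediction follows from \eqref{eq:MKG}. If the initial state is close to a moving ground state, then the charge stays concentrated near a point $Y(t)$ for $0\le t\le T/\eps$, where $T$ is arbitrary. Moreover,
\begin{equation}\label{eq:sketch}
\eps Y(t)=z(\eps t)+O(\eps),\qquad \eps Y(t)=z_\eps(\eps t)+o(\eps),
\end{equation}
where $z$ is the trajectory given by the Lorentz force alone and $z_\eps$ is the one given by \eqref{eq:LLcov}. The first estimate needs only a binding inequality, which can be met for every $g$. The second also needs ground states that are even about a point. We prove that they are even when $g$ is small, with $g$ independent of $\eps$. The precise statements are Theorems~\ref{thm:one} and~\ref{thm:two}.

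We next discuss earlier work; the book \cite{Spohn} gives the history of the problem. Effective equations of motion were derived by Komech, Kunze and Spohn \cite{KKS} for a particle coupled to a scalar field. Kunze and Spohn \cite{KS} derived them, with radiation reaction, for the Abraham model. In these models the charge distribution is prescribed and is rigid in one inertial frame, so Lorentz invariance is lost. A covariant model of a rigid charge is studied in \cite{AK}, and point charges with modified vacuum equations are studied in \cite{Kiessling}.

In a relativistic setting, Gralla, Harte and Wald \cite{GHW} obtained the self-force from the conservation laws. They \emph{assume} a family of solutions that shrinks smoothly to a world line. Concentration is also a hypothesis in the derivation of the Lorentz force by Babin and Figotin \cite{BF}.

The closest result in which the survival of the particle is proved is due to Long and Stuart \cite{LS}. They derive the Lorentz force law for solitons of a nonlinear Maxwell--Klein--Gordon system with one scalar field, in a limit where the electromagnetic coupling tends to zero. In that limit the self-field disappears from the mass, and radiation reaction is not resolved. Analogous results on geodesic motion are in \cite{Stuart,Yang}. For existence and orbital stability of charged solitons, see \cite{BeFo}. To our knowledge, neither estimate in \eqref{eq:sketch} has been proved before for a Lorentz invariant matter model coupled to Maxwell's equations at fixed charge.

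Our method comes from the work of Fr\"ohlich, Jonsson and Lenzmann on boson stars \cite{FJL}; see also \cite{FGJS}. They combine the energy with almost conserved quantities, using multipliers that follow the soliton. They bound the resulting Lyapunov functional from below and from above, and close the estimates with a spatially weighted quantity. We keep this scheme, with three changes.
\begin{itemize}
\item The lower bound comes from an exact identity and the binding inequality. No assumption on the kernel of a Hessian is needed.
\item A weighted moment of the energy is added to the functional. It cancels a term that is linear in the perturbation.
\item The argument is run a second time, after the energy of the radiation of a point charge has been subtracted. This shows that no energy of order $\eps$ goes anywhere else, and it yields the radiation reaction.
\end{itemize}

The paper is arranged as follows. Section~\ref{sec:bal} contains the balance laws and our two assumptions, and Section~\ref{sec:thm} the theorems. Sections~\ref{sec:gs}--\ref{sec:up} provide the estimates, which are combined in Sections~\ref{sec:pf1} and~\ref{sec:pf2}. Appendix~\ref{app:point} treats the field of a point charge, and Appendix~\ref{app:ass} verifies the assumptions.

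\paragraph{Notation.} We write $\|\cdot\|_p$ for the norm of $L^p(\RR^3)$ and $\langle\cdot,\cdot\rangle$ for the real $L^2$ pairing. A dot is a derivative in $t$, and a prime is a derivative in $\tau=\eps t$. We fix a smooth radial function $0\le\eta\le1$ with $\eta=1$ for $|x|\le1$ and $\eta=0$ for $|x|\ge2$, and set
\[
\psi_R(x):=x\,\eta(x/R).
\]
This map is odd. Its Jacobian $D\psi_R$ is bounded uniformly in $R$ and equals $\Id$ for $|x|\le R$. Positive constants $C,c$ never depend on $\eps$.

\section{Balance laws and the rest mass}\label{sec:bal}

A solution of \eqref{eq:MKG} is called \emph{regular} if $(\phi,\chi,A)\in C^\infty(\RR;H^k)$ for all $k$. Eardley and Moncrief \cite{EM} proved global existence and persistence of regularity for the Yang--Mills--Higgs equations in the temporal gauge. Their theorem covers any compact gauge group and any nonnegative invariant polynomial potential of degree at most four. It applies to \eqref{eq:W}, with $U(1)$ acting on $\mathbb C\oplus\RR$. Thus Cauchy data that lie in every $H^k$ and satisfy Gauss' law have a unique regular solution.

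Fix $\cA$, in $C^\infty(\RR;H^k)$ for all $k$, such that $\cE=-\partial_\tau\cA$ and $\cB=\curl\cA$ solve the vacuum Maxwell equations. We subtract the incoming wave from the total field and write
\[
F=(E,B):=(E^{\rm tot},B^{\rm tot})-\eps(\cE,\cB)(\eps t,\eps x).
\]
Then $F$ solves Maxwell's equations with sources $g\rho$ and $gj$. Define
\begin{align*}
\emat&=\tfrac12\big(|\partial_t\phi|^2+|\nabla_A\phi|^2+(\partial_t\chi)^2+|\nabla\chi|^2\big)+W,& \en&=\emat+\tfrac12|F|^2,\\
\pmat&=-\RE(\overline{\partial_t\phi}\,\nabla_A\phi)-\partial_t\chi\nabla\chi,& \mo&=\pmat+E\times B,
\end{align*}
and let $H=\int\en\dd x$ and $P=\int\mo\dd x$. Each of $|\rho|$, $|j|$, $|\pmat|$ is at most $\emat$. The usual computation with the stress-energy tensor gives, for regular solutions,
\begin{gather}
\partial_t\rho+\dv j=0,\qquad \partial_t\en+\dv\mo=\eps g\,j\cdot\cE(\eps t,\eps x),\label{eq:local}\\
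\dot H=\eps g\int j\cdot\cE\dd x,\qquad \dot P=\eps g\int(\rho\,\cE+j\times\cB)\dd x.\label{eq:Ehr}
\end{gather}

We now define the particle at rest. For real triples $U=(u,\chi,w)\in X:=H^1\times H^1\times L^2$, let
\begin{gather*}
I_0(U)=\int\tfrac12\big(w^2+|\nabla u|^2+|\nabla\chi|^2\big)+W(u,\chi)\dd x,\qquad n(U)=\int uw\dd x,\\
I(U)=I_0(U)+g^2\cD(uw),\qquad \cD(\rho)=\tfrac12\langle\rho,(-\Delta)^{-1}\rho\rangle .
\end{gather*}
Thus $I(U)$ is the energy of the state with $\phi=u$ and $\partial_t\phi=-\iu w$, together with its Coulomb field. Put
\[
m(s):=\inf\{I(U):n(U)=s\},\qquad m_*:=m(N),
\]
where $N>0$ is fixed. A \emph{ground state} is a minimizer for $m(N)$ with $u\ge0$.

\begin{ass}[Binding]\label{ass:A}
We have $m(N)<\mu N$, and $m(N)/N<m(s)/s$ for all $0<s<N$.
\end{ass}

\begin{ass}[Evenness]\label{ass:B}
Every ground state is even about some point of $\RR^3$.
\end{ass}

The second assumption excludes a permanent electric dipole moment, whose effect on the motion would be of the same order as radiation reaction. The next proposition is proved in Appendix~\ref{app:ass}.

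\begin{proposition}\label{prop:ass}
\emph{(i)} For every $g>0$ and every sufficiently large $h$, Assumption~\ref{ass:A} holds for some $N>0$.

\emph{(ii)} For every $h>0$ and every sufficiently large $N$, there is $g_0>0$ such that Assumptions~\ref{ass:A} and~\ref{ass:B} hold for all $0<g\le g_0$.
\end{proposition}

\section{The main theorems}\label{sec:thm}

We measure the distance to the moving ground states by the \emph{Lyapunov functional}
\begin{equation}\label{eq:S}
\Ly:=\gamma\,(H-v\cdot P)-m_*,\qquad v:=P/H,\qquad\gamma:=(1-|v|^2)^{-1/2}.
\end{equation}
Equivalently, $\Ly=M-m_*$, where $M=\sqrt{H^2-|P|^2}$ is the invariant mass. We show in Section~\ref{sec:low} that $|v|<1$ and $\Ly\ge0$ whenever $\int\rho=N$. The position of the particle is its local centre of charge.

\begin{Def}\label{def:centre}
Let $L=\eps^{-1/4}$. A point $Y$ is a \emph{centre} of a state if $\int\psi_L(x-Y)\rho\dd x=0$ and the ball $|x-Y|<L/4$ carries more than half of $\int\emat\dd x$.
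\end{Def}

The states considered below have exactly one centre, by Proposition~\ref{prop:centre}.

Let $V(p)=p/\sqrt{m_*^2+|p|^2}$ and $\Lor(\tau,z,p)=q\big(\cE(\tau,z)+V(p)\times\cB(\tau,z)\big)$. Given $p_0\in\RR^3$, let $(z,p)$ solve
\begin{equation}\label{eq:Lorentz}
z'=V(p),\qquad p'=\Lor(\tau,z,p),\qquad (z,p)(0)=(0,p_0).
\end{equation}

\begin{theorem}[Lorentz force]\label{thm:one}
Suppose that Assumption~\ref{ass:A} holds. Fix $\cA$, $p_0$ and $T,C_0>0$. There are $\eps_0,C,c>0$ with the following property. Let $0<\eps\le\eps_0$, and consider a regular solution of \eqref{eq:MKG} with $\int\rho\dd x=N$ and
\begin{equation}\label{eq:init}
\Ly(0)\le C_0\eps,\qquad |P(0)-p_0|\le C_0\eps,\qquad |Y(0)|\le C_0 .
\end{equation}
Then for $0\le t\le T/\eps$ the solution has a unique centre $Y(t)$, and
\begin{gather}
\Ly(t)\le C\eps,\qquad \int_{|x-Y(t)|>s}\emat\dd x\le C(\eps+e^{-cs})\quad\text{for all }s\ge0,\label{eq:res1}\\
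|\eps Y(t)-z(\eps t)|+|P(t)-p(\eps t)|\le C\eps .\label{eq:res2}
\end{gather}
\end{theorem}

For a world line with four-velocity $\fu$, the Abraham--Lorentz--Dirac force, per unit of $\tau$, is the spatial part of
\begin{equation}\label{eq:ALD}
\frac{q^2}{6\pi\fu^0}\Big[\frac{\mathrm d^2\fu}{\mathrm ds^2}-\Big(\frac{\mathrm d\fu}{\mathrm ds}\cdot\frac{\mathrm d\fu}{\mathrm ds}\Big)\fu\Big].
\end{equation}
Let $\Rad(\tau,z,p)$ be this force, evaluated on the solution of the differential equations in \eqref{eq:Lorentz} that passes through $(z,p)$ at time $\tau$. It is a smooth function, and \eqref{eq:LLcov} is the system
\begin{equation}\label{eq:LL}
z_\eps'=V(p_\eps),\qquad p_\eps'=\Lor(\tau,z_\eps,p_\eps)+\eps\,\Rad(\tau,z_\eps,p_\eps).
\end{equation}

In the second theorem we suppose that the wave has not yet reached the particle at time zero. Then $z$ continues smoothly to $\tau<0$ as a uniform motion. We denote by $F_0$ the retarded Li\'enard--Wiechert field of a point charge $q$ on this world line.

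\begin{theorem}[Radiation reaction]\label{thm:two}
Suppose that Assumptions~\ref{ass:A} and~\ref{ass:B} hold, and that $(\cE,\cB)$ vanishes near $(\tau,\xi)=(0,0)$. Consider a family of solutions as in Theorem~\ref{thm:one} with $\Ly(0)=o(\eps)$. Let $(z_\eps,p_\eps)$ solve \eqref{eq:LL} with initial value $(\eps Y(0),P(0))$. Then, as $\eps\to0$,
\begin{equation}\label{eq:res3}
\sup_{0\le t\le T/\eps}|\eps Y(t)-z_\eps(\eps t)|=o(\eps).
\end{equation}
Moreover, for every $s>0$,
\begin{equation}\label{eq:res4}
\sup_{0\le\tau\le T}\int_{|\xi-z(\tau)|>s}\big|\eps^{-2}F(\tau/\eps,\xi/\eps)-F_0(\tau,\xi)\big|^2\dd\xi\to0 .
\end{equation}
\end{theorem}

\begin{remark}
(a) For every $p_0$ there are regular data that satisfy \eqref{eq:init} for some $C_0$ and have $\Ly(0)=O(\eps^2)$; see Remark~\ref{rem:data}.

(b) The particle keeps its shape. By \eqref{eq:res1} and Propositions~\ref{prop:comp} and~\ref{prop:dec}, its rest profile approaches the set of ground states in $X$, uniformly in $t$.

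(c) The bound $\Ly\le C\eps$ has the optimal order; see Remark~\ref{rem:opt}.

(d) We obtain no rate in \eqref{eq:res3}, and we do not know whether Assumption~\ref{ass:B} holds for large $g$.
\end{remark}

The proofs proceed as follows. We first write $\Ly=\Li+\cQ_v(f)$. The internal excitation $\Li\ge0$ controls the matter that has left the particle. The quadratic form $\cQ_v$ is positive, and $f$ is the part of $F$ that is not a Coulomb field. Because the velocity in \eqref{eq:S} follows the solution, the leading part of $\dot\Ly$ is proportional to $\eps(\dot Y-v)$. This is only $O(\eps\sqrt\Ly)$, which is too large for Gronwall's inequality. However, $\dot Y-v$ is essentially the time derivative of a moment $Z$ of the energy density. Integrating by parts in time gives $\Ly=O(\eps)$.

At order $\eps$, the functional $\Ly$ splits into the contribution of $F_0$ and a nonnegative defect. The contribution of $F_0$ satisfies the same balance law as $\Ly$ itself. A second application of Gronwall's inequality shows that the defect vanishes in the limit, and \eqref{eq:LL} follows.

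\section{Properties of states of nearly minimal energy}\label{sec:gs}

In this section we show that states of nearly minimal energy are concentrated. We suppose Assumption~\ref{ass:A} and allow $g=0$.

\begin{proposition}\label{prop:comp}
If $n(U_k)=N$ and $I(U_k)\to m_*$, then a subsequence of $(U_k)$ converges in $X$ after translations. In particular, ground states exist.
\end{proposition}

\begin{proposition}\label{prop:tail}
There are $\delta_0,C,c>0$ with the following property. If $n(U)=N$ and $\Sigma:=I(U)-m_*\le\delta_0$, then for some $y\in\RR^3$ and all $s\ge0$,
\[
G(s):=\int_{|x-y|>s}\big(w^2+u^2+\chi^2+|\nabla u|^2+|\nabla\chi|^2\big)\dd x\le C(\Sigma+e^{-cs}).
\]
\end{proposition}

We begin with some elementary facts. Clearly $I_0(U)\ge\frac12\|U\|_X^2\ge|n(U)|$. Since $W\ge\frac12\mu^2u^2-h^2\chi u^2$, the H\"older and Sobolev inequalities give
\begin{equation}\label{eq:weak}
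\mu|n(U)|\le\tfrac12\int(w^2+\mu^2u^2)\dd x\le\big(1+C\min\{\|\chi\|_3,\|\nabla\chi\|_2\}\big)I_0(U).
\end{equation}
Multiplying $w$ by a constant shows that $m$ is even and that $m(s)\le m(\lambda s)\le\lambda^2m(s)$ for $\lambda\ge1$. Multiplying $U$ by a small constant shows that $m(s)\to0$ as $s\to0$. So $m$ is continuous, and nondecreasing in $|s|$. With $\omega_*:=m_*/N<\mu$, Assumption~\ref{ass:A} therefore yields
\begin{equation}\label{eq:slope}
m(N-s)\ge m_*-\omega_*|s|\qquad\text{for all }s\in\RR .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:comp}]
We use concentration compactness \cite{Lions}. The sequence is bounded in $X$. By \eqref{eq:weak} and $m_*<\mu N$, we have $\liminf\|\chi_k\|_3>0$. After translations and extraction, $U_k\rightharpoonup U\ne0$. We claim that
\begin{equation}\label{eq:BL}
I(U_k)=I(U)+I(U_k-U)+o(1),\qquad N=n(U)+n(U_k-U)+o(1).
\end{equation}
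For $n$ and $I_0$ this is the Brezis--Lieb splitting \cite{BL}. For the Coulomb term, write
\[
u_kw_k=uw+(u_k-u)(w_k-w)+u(w_k-w)+(u_k-u)w .
\]
The second term tends to zero weakly in $L^{6/5}\subset\dot H^{-1}$, and the fourth tends to zero strongly in $L^{6/5}$. The third tends to zero strongly in $\dot H^{-1}$, because multiplication by $u\in L^3$ is compact from $L^2$ to $\dot H^{-1}$. This proves \eqref{eq:BL}.

With $s=n(U)$ we obtain $m_*\ge I(U)+m(N-s)$. As $I(U)>0$, this forces $s>0$. If $s<N$, then $m_*\ge m(s)+m(N-s)>\omega_*N$, which is false. Hence $s\ge N$, so $I(U)\ge m_*$ and $I(U_k-U)\to0$. Finally, replacing $(u,w)$ by $(|u|,w\operatorname{sgn}u)$ turns a minimizer into a ground state.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tail}]
Let $\delta>0$ be small. By Proposition~\ref{prop:comp} and a contradiction argument, there are $\delta_0\le1$ and $s_0\ge1$ such that $\Sigma\le\delta_0$ implies $G(s_0)\le\delta$ for some $y$. We may take $y=0$.

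For $s\ge2s_0$, let $\theta$ be the radial function that equals $1$ for $|x|\le s$, vanishes for $|x|\ge s+1$, and is linear in $|x|$ in between. Put
\[
U_1=\theta U,\qquad U_2=(1-\theta)U,\qquad \beta=G(s)-G(s+1).
\]
The Sobolev constants of the sets $\{s<|x|<s+1\}$ and $\{|x|>s\}$ are bounded uniformly in $s\ge1$. Hence
\[
I_0(U)\ge I_0(U_1)+I_0(U_2)-C\beta,\qquad |N-n(U_1)-n(U_2)|\le C\beta,
\]
and the $L^1$ and $L^{6/5}$ norms of $uw$ on $\{|x|>s\}$ are at most $CG(s)$.

Consider the Coulomb interaction between $\theta^2uw$ and $(1-\theta^2)uw$. The part of the first density in $|x|\le s_0$ contributes at most $CG(s)/s$ in absolute value. The rest contributes at most $C\delta G(s)$, by the Hardy--Littlewood--Sobolev inequality. Since $\cD\ge0$, we find
\[
\cD(uw)\ge\cD(\theta^2uw)-C(\delta+s^{-1})G(s).
\]
We bound $I(U_1)$ from below by \eqref{eq:slope} and obtain
\[
\Sigma\ge I_0(U_2)-\omega_*|n(U_2)|-C\beta-C(\delta+s^{-1})G(s).
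\]
By \eqref{eq:weak}, $\mu|n(U_2)|\le(1+C\sqrt\delta)I_0(U_2)$. Also $I_0(U_2)\ge\frac12G(s+1)$ and $G(s)=G(s+1)+\beta$. The constants so far do not depend on $\delta$. Since $\omega_*<\mu$, we can fix $\delta$ small and then $s_1$ large so that $G(s+1)\le C(\Sigma+\beta)$ for $s\ge s_1$. This gives the hole-filling inequality (compare \cite{Widman})
\[
G(s+1)\le\Sigma+\frac C{C+1}G(s),\qquad s\ge s_1 .
\]
The proposition follows by iteration.
\end{proof}

\section{Decomposition and the bound from below}\label{sec:low}

We now decompose a state into a rest profile, its Coulomb field and a remainder. For any $|v|<1$, let $\gamma=(1-|v|^2)^{-1/2}$. Let $\Lambda$ be the linear map that stretches the direction of $v$ by $\gamma$ and fixes its orthogonal complement. The electric field of a unit charge in uniform motion is
\[
K_v(x)=\frac{\gamma x}{4\pi|\Lambda x|^3}.
\]
We split the electromagnetic field as
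\begin{equation}\label{eq:split}
F=\cC+f,\qquad \cC:=g\,(K_v*\rho,\ v\times K_v*\rho).
\end{equation}
For $f=(f^E,f^B)$ we put
\begin{equation}\label{eq:Q}
\cQ_v(f):=\gamma\int\tfrac12|f|^2-v\cdot(f^E\times f^B)\dd x\ \ge\ \tfrac12\gamma(1-|v|)\|f\|_2^2 .
\end{equation}

Let $\sigma=\phi/|\phi|$ where $\phi\neq0$, and $\sigma=1$ elsewhere. Define real functions $\alpha,a_0$ and a real vector field $a$, almost everywhere, by
\[
\bar\sigma\,\partial_t\phi=\alpha-\iu a_0,\qquad\bar\sigma\,\nabla_A\phi=\nabla|\phi|+\iu a .
\]
Then $\rho=|\phi|a_0$ and $j=|\phi|a$. The \emph{rest profile} $U\in X$ is defined by
\[
U(\Lambda x)=\big(|\phi(x)|,\ \chi(x),\ a_0(x)/\gamma\big).
\]
Since $\det\Lambda=\gamma$, we have $n(U)=\int\rho\dd x$.

\begin{proposition}\label{prop:dec}
For every state of finite energy with $\dv E=g\rho$ and $\int\rho=N$, and for every $|v|<1$,
\begin{equation}\label{eq:ident}
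\gamma(H-v\cdot P)-m_*=\Li+\cQ_v(f),
\end{equation}
where
\begin{equation}\label{eq:Sint}
\Li:=I(U)-m_*+\frac\gamma2\int(\alpha+v\cdot\nabla|\phi|)^2+|a-va_0|^2+(\partial_t\chi+v\cdot\nabla\chi)^2\dd x\ \ge0 .
\end{equation}
\end{proposition}

\begin{proof}
We have $\pmat=a_0a-\alpha\nabla|\phi|-\partial_t\chi\nabla\chi$, and $|k|^2-(v\cdot k)^2=|\Lambda^{-1}k|^2$ for $k\in\RR^3$. Completing squares, we see that $\emat-v\cdot\pmat$ equals one half of the integrand in \eqref{eq:Sint} plus
\[
\tfrac12\big(\gamma^{-2}a_0^2+|\Lambda^{-1}\nabla|\phi||^2+|\Lambda^{-1}\nabla\chi|^2\big)+W .
\]
The integral of this expression, multiplied by $\gamma$, is $I_0(U)$.

For the electromagnetic field, define $\tilde E(\Lambda x)=\gamma^{-1}\Lambda E(x)$. Then
\[
\cQ_v(F)=\tfrac\gamma2\|B-v\times E\|_2^2+\tfrac12\|\tilde E\|_2^2 .
\]
Let $u,w$ be the first and third components of $U$. Gauss' law becomes $\dv\tilde E=guw$. The map $E\mapsto\tilde E$ sends $gK_v*\rho$ to $-g\nabla(-\Delta)^{-1}(uw)$, which is the gradient part of $\tilde E$. It therefore sends $f^E$ to the divergence-free part, and the two parts are orthogonal. Also $B-v\times E=f^B-v\times f^E$. Hence $\cQ_v(F)=g^2\cD(uw)+\cQ_v(f)$.
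\end{proof}

Since \eqref{eq:ident} is nonnegative for all $|v|<1$ and $m_*>0$, we have $H>|P|$. From now on $v=P/H$, so that \eqref{eq:ident} equals $\Ly$. Applying Proposition~\ref{prop:tail} to $U$, and Sobolev's inequality to the quartic part of $W$, we obtain the required lower bound.

\begin{corollary}\label{cor:low}
Suppose Assumption~\ref{ass:A} and $\Ly\le\delta_0$. Then $\|f\|_2^2\le C\Ly$ and $\|a-va_0\|_2^2\le2\Li$. Moreover, for some $y_0\in\RR^3$,
\begin{equation}\label{eq:taily}
\int_{|x-y_0|>s}\emat\dd x\le C(\Li+e^{-cs})\qquad\text{for all }s\ge0 .
\end{equation}
The constants depend on the state only through an upper bound for $\gamma$.
\end{corollary}

\begin{remark}\label{rem:data}
We construct admissible initial data. Let $U=(u,\chi_*,w)$ be a ground state, and let $\Phi=(-\Delta)^{-1}(uw)$. Variation in $w$ gives $w=(\omega-g^2\Phi)u$ for some $\omega\in\RR$. In this remark only, let $v=V(p_0)$, and put $k=\gamma\omega v+g\cA(0,0)$. Set
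\begin{gather*}
\phi=e^{\iu k\cdot x}\,u\circ\Lambda,\qquad \partial_t\phi=-e^{\iu k\cdot x}\big(v\cdot\nabla(u\circ\Lambda)+\iu\gamma\,w\circ\Lambda\big),\\
\chi=\chi_*\circ\Lambda,\quad\partial_t\chi=-v\cdot\nabla\chi,\quad A=\cA(0,\eps x)+g\gamma\,(\Phi\circ\Lambda)\,v,\quad E=gK_v*\rho .
\end{gather*}
Then $f=0$. The only nonzero term in \eqref{eq:Sint} comes from $a-va_0=g|\phi|\big(\cA(0,0)-\cA(0,\eps x)\big)$. By Proposition~\ref{prop:tail}, $\gamma(H-v\cdot P)=m_*+O(\eps^2)$.

The left side is $M\ge m_*$ times the hyperbolic cosine of the relative rapidity of $v$ and $P/H$. Hence $\Ly=O(\eps^2)$ and $P=p_0+O(\eps)$. The centre is bounded, by \eqref{eq:tailY} below.

To get regular data, approximate $U$ in $X$ and $\Phi$ in $\dot H^1$ by test functions, keeping $n(U)=N$ and $E=gK_v*\rho$. This changes $H$ and $P$ as little as we like.
\end{remark}

\section{Dynamics of the centre}\label{sec:dyn}

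In this section we derive the modulation equations. Consider a solution as in Theorem~\ref{thm:one}. By \eqref{eq:Ehr}, $|\dot H|+|\dot P|\le C\eps H$. Since $M\ge m_*$, it follows that
\begin{equation}\label{eq:apriori}
H\le C,\qquad\gamma=H/M\le C,\qquad|\dot H|+|\dot P|\le C\eps\qquad\text{for }0\le t\le T/\eps .
\end{equation}
In Sections~\ref{sec:dyn}--\ref{sec:up}, $\eps$ is small, and we work on an interval $[0,t_*]\subset[0,T/\eps]$ on which
\begin{equation}\label{eq:boot}
\Ly\le\eps^{1/2}=L^{-2}.
\end{equation}
We abbreviate
\[
\kappa:=\Li+\eps^2 .
\]
It matters for Theorem~\ref{thm:two} that $\kappa$ does not contain the energy of the radiation.

\begin{proposition}\label{prop:centre}
There is a unique centre $Y(t)$. It is of class $C^1$, it satisfies $|\dot Y-v|\le C\sqrt\kappa$, and
\begin{equation}\label{eq:tailY}
\int_{|x-Y|>s}\emat\dd x\le C(\Li+e^{-cs})\qquad\text{for all }s\ge0.
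\end{equation}
For every function $\Gamma$ on $\RR^3$ that is bounded together with its first two derivatives,
\begin{equation}\label{eq:point}
\int\Gamma(\eps x)\,(\rho,j)\dd x=N\,\Gamma(\eps Y)\,(1,\dot Y)+O\big(\kappa\|\Gamma\|_{C^2}\big).
\end{equation}
\end{proposition}

Inserting \eqref{eq:point} into \eqref{eq:Ehr} gives the following.

\begin{corollary}\label{cor:mod}
With $\cE$ and $\cB$ evaluated at $(\eps t,\eps Y)$,
\[
\dot H=\eps q\,\cE\cdot\dot Y+O(\eps\kappa),\qquad\dot P=\eps q(\cE+\dot Y\times\cB)+O(\eps\kappa).
\]
\end{corollary}

\begin{proof}[Proof of Proposition~\ref{prop:centre}]
Let $y_0$ be as in \eqref{eq:taily}. Since $\int\emat\ge N$, the ball of radius $L/4$ about $y_0$ carries more than half of $\int\emat$. So every centre lies in the ball $|Y-y_0|\le L/2$.

On this ball the function $J(Y)=\int\psi_L(x-Y)\rho\dd x$ has derivative $-N\,\Id+O(\kappa)$. Also $|J(y_0)|\le C(1+L\Li)\le C$. The map $Y\mapsto Y+J(Y)/N$ is therefore a contraction of the ball, and its fixed point satisfies $|Y-y_0|\le C$. This proves existence, uniqueness and \eqref{eq:tailY}. The second condition in Definition~\ref{def:centre} is open, so $Y\in C^1$ by the implicit function theorem.

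Differentiating $J(Y)=0$ in time gives $\int D\psi_L(x-Y)(j-\dot Y\rho)\dd x=0$. Hence $\dot Y$ is bounded and
\begin{equation}\label{eq:Ydot}
N\dot Y=\int j\dd x+O(\kappa).
\end{equation}
Since $j-v\rho=|\phi|(a-va_0)$, Corollary~\ref{cor:low} gives $|\dot Y-v|\le C\sqrt\kappa$.

By \eqref{eq:tailY} and \eqref{eq:boot}, $\int\min\{|x-Y|,2L\}^2\emat\dd x\le C$. Using $J(Y)=0$ and the Cauchy--Schwarz inequality, we deduce
\[
\Big|\int\psi_L(x-Y)\otimes j\dd x\Big|=\Big|\int\psi_L(x-Y)\otimes|\phi|(a-va_0)\dd x\Big|\le C\sqrt\kappa .
\]
Now write $\Gamma(\eps x)=\Gamma(\eps Y)+\eps\nabla\Gamma(\eps Y)\cdot\psi_L(x-Y)+\text{remainder}$. The remainder is $O(\eps^2|x-Y|^2)$ for $|x-Y|\le L$ and $O(1)$ elsewhere, so it contributes $O(\kappa)$. The linear term contributes $O(\eps\sqrt\kappa)=O(\kappa)$. Together with \eqref{eq:Ydot}, this proves \eqref{eq:point}.
\end{proof}

\section{Dynamics of a weighted energy}\label{sec:weight}

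In this section we express $\dot Y-v$ as a time derivative, up to small terms. Let $0<r\le1$ be a constant, to be chosen later, and let $R=r/\eps\ge1$. Define
\begin{align*}
Z&:=\int\psi_R(x-Y)\,\en\dd x,\\
\Theta&:=\int\big(\Id-D\psi_R(x-Y)\big)\big(E\times B-\tfrac12|F|^2\dot Y\big)\dd x .
\end{align*}

\begin{proposition}\label{prop:Z}
We have
\begin{equation}\label{eq:Zdot}
\dot Z=P-H\dot Y-\Theta+O(\kappa),\qquad|\Theta|\le C(\Ly+\eps),
\end{equation}
with constants that may depend on $r$. With a constant $C_1$ independent of $r$,
\begin{equation}\label{eq:Zbound}
|Z|\le C_1(1+r\Ly/\eps).
\end{equation}
\end{proposition}

The first moment of the Coulomb energy density is not absolutely convergent. The next lemma provides the cancellation that we need. Let $\cC_{\rm pt}=q(K_v,v\times K_v)(x-Y)$.

\begin{lemma}\label{lem:coul}
For $s\ge1$, and with constants independent of $r$,
\begin{align}
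\|\cC-\cC_{\rm pt}\|_{L^2(|x-Y|>s)}&\le C(s^{-3/2}+\Li),\label{eq:c1}\\
\int_{|x-Y|<s}|x-Y|^2|\cC|^2\dd x&\le C(s+s^2\Li^2),\label{eq:c2}\\
\Big|\int_{|x-Y|>s}\psi_R(x-Y)\big(\emat+\tfrac12|\cC|^2\big)\dd x\Big|&\le C(s^{-1}+R\,\Li).\label{eq:c3}
\end{align}
\end{lemma}

\begin{proof}
Take $Y=0$. Convolution with $K_v$ is bounded from $L^{6/5}$ to $L^2$. In particular $\|\cC\|_2\le C$.

Split $\rho$ at radius $s/2$. By \eqref{eq:tailY} and Sobolev's inequality, the outer part is $O(\Li+e^{-cs})$ in $L^1\cap L^{6/5}$. So its field, and the field of a point charge of the same total charge, satisfy the bound in \eqref{eq:c1}. For the inner part we use
\[
|K_v(x-\tilde x)-K_v(x)|\le C|\tilde x||x|^{-3}\quad(|\tilde x|\le|x|/2),\qquad\int_{|\tilde x|<s/2}|\tilde x||\rho|\dd\tilde x\le C(1+s\Li).
\]
This proves \eqref{eq:c1}. It follows that $\|\cC\|_{L^2(|x|>\lambda)}\le C(\lambda^{-1/2}+\Li)$ for $\lambda\ge1$. Summing over dyadic shells gives \eqref{eq:c2}.

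The matter term in \eqref{eq:c3} is bounded by means of \eqref{eq:tailY}. The function $\psi_R|\cC_{\rm pt}|^2$ is odd, so its integral over each shell $\lambda<|x|<2\lambda$ vanishes. The integral of $\psi_R|\cC|^2$ over that shell is therefore at most
\[
C\lambda(\lambda^{-1/2}+\Li)(\lambda^{-3/2}+\Li)\le C(\lambda^{-1}+\lambda\Li).
\]
We sum over $\lambda=2^ks\le2R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Z}]
By \eqref{eq:local} and $\eps\psi_R(x)=\psi_r(\eps x)$,
\[
\dot Z=\int D\psi_R(x-Y)(\mo-\en\dot Y)\dd x+g\int\psi_r(\eps x-\eps Y)\,\big(j\cdot\cE(\eps t,\eps x)\big)\dd x .
\]
The last integral is $O(\kappa)$ by \eqref{eq:point}, since $\psi_r(0)=0$. The matter in $|x-Y|>R$ has energy $O(\kappa)$. This gives the identity in \eqref{eq:Zdot}. Further,
\[
|\Theta|\le C\|F\|^2_{L^2(|x-Y|>R)}\le C(R^{-1}+\Ly).
\]
Finally, write
\begin{equation}\label{eq:Zsplit}
Z=\int\psi_R\big(\emat+\tfrac12|\cC|^2\big)\dd x+\int\psi_R\,(\cC\cdot f)\dd x+\tfrac12\int\psi_R|f|^2\dd x .
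\end{equation}
By Lemma~\ref{lem:coul}, the three terms are bounded by constant multiples of $1+R\Li$, $(\sqrt R+R\Li)\sqrt\Ly$ and $R\Ly$, respectively. Each is at most $C(1+R\Ly)$.
\end{proof}

\section{The bound from above}\label{sec:up}

We show that the Lyapunov functional, corrected by a multiple of $Z$, is almost conserved. Let
\[
b_\eps:=\frac qM\big(\cE(\eps t,\eps Y)+v\times\cB(\eps t,\eps Y)\big).
\]
This vector does not depend on $r$. By \eqref{eq:apriori} and Proposition~\ref{prop:centre}, $|b_\eps|\le C$ and $|\dot b_\eps|\le C\eps$.

\begin{proposition}\label{prop:up}
We have
\begin{equation}\label{eq:up}
\frac{\mathrm d}{\mathrm dt}\big(\Ly+\eps\,b_\eps\cdot Z\big)=\eps\,\dot b_\eps\cdot Z-\eps\,b_\eps\cdot\Theta+O(\eps\kappa).
\end{equation}
Moreover, $\Ly\le C\eps$ on $[0,t_*]$, with $C$ independent of $t_*$.
\end{proposition}

\begin{proof}
From $M^2=H^2-|P|^2$ we get $\dot\Ly=\gamma(\dot H-v\cdot\dot P)$. No term with $\dot v$ appears. Corollary~\ref{cor:mod} gives
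\[
\dot\Ly=\eps q\gamma\,(\cE+v\times\cB)\cdot(\dot Y-v)+O(\eps\kappa)=\eps\,b_\eps\cdot(H\dot Y-P)+O(\eps\kappa).
\]
Inserting \eqref{eq:Zdot} yields \eqref{eq:up}.

Fix $r$ so small that $C_1r\sup|b_\eps|\le\frac12$. Then $\eps|b_\eps\cdot Z|\le\frac12\Ly+C\eps$, and the right side of \eqref{eq:up} is $O\big(\eps(\Ly+\eps)\big)$. Using \eqref{eq:init}, we obtain
\[
\Ly(t)\le C\eps+C\eps\int_0^t\big(\Ly(t_1)+\eps\big)\dd t_1 .
\]
Since $\eps t\le T$, Gronwall's inequality completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:one}}\label{sec:pf1}

For small $\eps$, Proposition~\ref{prop:up} improves \eqref{eq:boot} strictly. By continuity we may take $t_*=T/\eps$. This and \eqref{eq:tailY} prove \eqref{eq:res1}. We now know that $Z=O(1)$, $\Theta=O(\eps)$ and $\kappa=O(\eps)$.

It remains to identify the trajectory. Put $y(\tau)=\eps Y(\tau/\eps)$, so that $y'=\dot Y$. The following lemma removes the rapid oscillations of $y'$. It will be used for both theorems.

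\begin{lemma}\label{lem:ode}
Let $\pi,\ell\in C^1([0,T];\RR^3)$ with $\pi=O(1)$, and let $k$ be continuous. Suppose that, for some $\delta\le1$,
\[
\ell=O(\delta),\qquad(y+\ell)'=V(\pi)+O(\delta),\qquad\pi'=q(\cE+y'\times\cB)+k+O(\delta),
\]
with the fields evaluated at $(\tau,y)$. Then $\tilde y=y+\ell$ and $\tilde\pi=\pi+q\,\ell\times\cB(\tau,y)$ satisfy
\[
\tilde y'=V(\tilde\pi)+O(\delta),\qquad\tilde\pi'=\Lor(\tau,\tilde y,\tilde\pi)+k+O(\delta).
\]
\end{lemma}

\begin{proof}
We have $(\tilde y,\tilde\pi)=(y,\pi)+O(\delta)$, which gives the first equation. Since $y'$ is bounded, $\tilde\pi'=q(\cE+\tilde y'\times\cB)+k+O(\delta)$. We insert the first equation into this one.
\end{proof}

Take $\pi=P$ and $\ell=\eps Z/H$. By \eqref{eq:Zdot} and \eqref{eq:apriori},
\[
(y+\ell)'=\dot Y+\dot Z/H+O(\eps)=P/H+O(\eps)=V(P)+O(\eps),
\]
where the last step uses $M=m_*+O(\eps)$. By Corollary~\ref{cor:mod}, the lemma applies with $k=0$ and $\delta=\eps$. Thus $(\tilde y,\tilde\pi)$ satisfies \eqref{eq:Lorentz}, including the initial condition, up to $O(\eps)$. Gronwall's inequality gives \eqref{eq:res2}.\qed

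\section{Proof of Theorem~\ref{thm:two}}\label{sec:pf2}

In this section all quantities are functions of $\tau\in[0,T]$, and all limits as $\eps\to0$ are uniform in $\tau$. By Theorem~\ref{thm:one}, Proposition~\ref{prop:centre} and Corollary~\ref{cor:mod}, the functions $y$, $P$, $H$ converge in $C^1([0,T])$ to $z$, $p$, $\sqrt{m_*^2+|p|^2}$. Consequently
\begin{equation}\label{eq:bconv}
b_\eps\to b:=p'/m_*\qquad\text{in }C^1([0,T]).
\end{equation}

We introduce the analogues of $\cC$, $f$, $Z$ and $\Theta$ for the point charge:
\begin{gather*}
\cC_0=q(K_{z'},z'\times K_{z'})(\xi-z),\qquad f_0=F_0-\cC_0,\\
\zeta=\int\psi_r(\xi-z)\big(\cC_0\cdot f_0+\tfrac12|f_0|^2\big)\dd\xi,\\
\vartheta=\int\big(\Id-D\psi_r(\xi-z)\big)\big(E_0\times B_0-\tfrac12|F_0|^2z'\big)\dd\xi ,
\end{gather*}
where $F_0=(E_0,B_0)$. Let $\Rad_0(\tau)=\Rad(\tau,z(\tau),p(\tau))$ and $\gamma_0=(1-|z'|^2)^{-1/2}$, and define
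\begin{equation}\label{eq:Pi}
\Pi^0(\tau)=-\int_0^\tau z'\cdot\Rad_0\dd\tau_1,\qquad\Pi(\tau)=-\int_0^\tau\Rad_0\dd\tau_1 .
\end{equation}
The next proposition concerns only the linear Maxwell equations. It is proved in Appendix~\ref{app:point}.

\begin{proposition}\label{prop:point}
We have $f_0\in C([0,T];L^2)$, $f_0(0)=0$ and $\zeta\in C^1$. Moreover,
\begin{equation}\label{eq:pt1}
\zeta'+\vartheta=\Pi-\Pi^0z',\qquad\cQ_{z'}(f_0)=\gamma_0(\Pi^0-z'\cdot\Pi).
\end{equation}
\end{proposition}

We have $(\gamma_0z')'=b$, $\gamma_0'=b\cdot z'$ and $(\Pi^0)'=z'\cdot\Pi'$. So \eqref{eq:pt1} gives $\cQ_{z'}(f_0)'=-b\cdot(\zeta'+\vartheta)$, that is,
\begin{equation}\label{eq:pt2}
\big(\cQ_{z'}(f_0)+b\cdot\zeta\big)'=b'\cdot\zeta-b\cdot\vartheta .
\end{equation}
This is the exact counterpart of \eqref{eq:up}.

\paragraph{Step 1. Weak convergence of the field.}
Let $F_\eps(\tau,\xi)=\eps^{-2}F(\tau/\eps,\xi/\eps)$, and define $\cC_\eps$ and $f_\eps$ in the same way. Then
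\[
\|f_\eps\|_2^2=\|f\|_2^2/\eps\le C,\qquad\|f_\eps(0)\|_2\to0 .
\]
The field $F_\eps$ solves Maxwell's equations with sources $g(\rho_\eps,j_\eps)=g\eps^{-3}(\rho,j)(\tau/\eps,\xi/\eps)$. By \eqref{eq:point}, these sources converge to $q(1,z')\delta_z$, uniformly on sets of test functions that are bounded in $C^2$. Hence $\cC_\eps\to\cC_0$ in distributions, and $F_\eps(0)\to\cC_0(0)=F_0(0)$.

The group generated by $(E,B)\mapsto(\curl B,-\curl E)$ preserves $C_c^\infty$. Duhamel's formula, paired with a test function, therefore shows that $F_\eps\to F_0$ in distributions. Since $f_\eps$ is bounded in $L^2$, we conclude that
\begin{equation}\label{eq:wk}
\langle f_\eps-f_0,\Gamma\rangle\to0\qquad\text{for every }\Gamma\in C([0,T];L^2).
\end{equation}

We also rescale \eqref{eq:c1} and \eqref{eq:c2}, and use $\Li\le C\eps$. For every fixed $0<s\le1$ this gives
\begin{equation}\label{eq:Cconv}
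\|\cC_\eps-\cC_0\|_{L^2(|\xi-z|>s)}\to0,\qquad\int_{|\xi-y|<s}|\xi-y|^2|\cC_\eps|^2\dd\xi\le Cs+o(1).
\end{equation}
It follows that $\psi_r(\cdot-y)\otimes\cC_\eps\to\psi_r(\cdot-z)\otimes\cC_0$ strongly in $L^2$.

\paragraph{Step 2. The defect.}
Define
\[
d_\eps:=\Li/\eps+\cQ_v(f_\eps-f_0)\ \ge0 .
\]
We claim that, with a constant $C_2$ independent of $r$,
\begin{equation}\label{eq:defect}
\begin{gathered}
\Ly/\eps=\cQ_{z'}(f_0)+d_\eps+o(1),\qquad\Theta/\eps=\vartheta+O(d_\eps)+o(1),\\
|Z-\zeta|\le C_2\,r\,d_\eps+o(1).
\end{gathered}
\end{equation}

Rescale the integrals in \eqref{eq:ident}, in $\Theta$, and in the last two terms of \eqref{eq:Zsplit}, and substitute $f_\eps=f_0+(f_\eps-f_0)$. By \eqref{eq:Cconv} we may replace $\cC_\eps$ by $\cC_0$ in each of them. The terms linear in $f_\eps-f_0$ tend to zero by \eqref{eq:wk}. The quadratic terms are controlled by $d_\eps$, by \eqref{eq:Q}, and in the case of $Z$ they carry the factor $|\psi_r|\le2r$. This proves the first two claims. It also shows that the last two terms of \eqref{eq:Zsplit} add up to $\zeta+O(rd_\eps)+o(1)$.

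It remains to treat the first term of \eqref{eq:Zsplit}. By \eqref{eq:c3}, the region $|x-Y|>s$ contributes at most $C(s^{-1}+rd_\eps)$. As $s$ is arbitrary, it suffices to prove that, for each fixed $s$,
\begin{equation}\label{eq:dipole}
\int_{|x-Y|<s}(x-Y)\big(\emat+\tfrac12|\cC|^2\big)\dd x\to0 .
\end{equation}

Take any sequence $\eps_k\to0$ and any times $\tau_k$, and translate the states so that $Y=0$. The rest profiles form a minimizing sequence. The translations in Proposition~\ref{prop:comp} are bounded, by \eqref{eq:tailY}. So along a subsequence the velocities converge, and the profiles converge in $X$ to a ground state.

The densities $\rho$ then converge in $L^1\cap L^{6/5}$ to some $\rho_\infty$. We have $\int\psi_L\rho=0$, and $\int_{|x|>\lambda}|\psi_L\rho|\le C(e^{-c\lambda}+L\Li)$ for all $\lambda$. Since $L\Li\to0$, we get $\int x\rho_\infty=0$. Hence the point of symmetry in Assumption~\ref{ass:B} is the origin.

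The integral in \eqref{eq:Sint} tends to zero. Therefore $\emat$ converges in $L^1$ to an even function, and $\cC$ converges in $L^2$ to an odd function. This proves \eqref{eq:dipole}, and with it \eqref{eq:defect}.

\paragraph{Step 3. The defect vanishes.}
In the variable $\tau$, equation \eqref{eq:up} reads
\[
(\Ly/\eps+b_\eps\cdot Z)'=b_\eps'\cdot Z-b_\eps\cdot\Theta/\eps+O(d_\eps+\eps).
\]
We subtract \eqref{eq:pt2} and integrate. Using \eqref{eq:bconv}, \eqref{eq:defect} and $d_\eps(0)=\Ly(0)/\eps\to0$, we find
\[
\big(1-C_2r\sup|b|\big)\,d_\eps(\tau)\le C\int_0^\tau d_\eps(\tau_1)\dd\tau_1+o(1).
\]
We decrease $r$, if necessary, so that $C_2r\sup|b|\le\frac12$. Gronwall's inequality gives $d_\eps\to0$. Thus $f_\eps\to f_0$ strongly in $L^2$, which together with \eqref{eq:Cconv} proves \eqref{eq:res4}. Moreover,
\begin{equation}\label{eq:second}
\kappa=o(\eps),\quad Z=\zeta+o(1),\quad\Theta=\eps\vartheta+o(\eps),\quad\Ly=\eps\cQ_{z'}(f_0)+o(\eps).
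\end{equation}

\paragraph{Step 4. The equation of motion.}
We remove the energy and momentum of the radiation by setting
\[
\pi^0=H-\eps\Pi^0,\qquad\pi=P-\eps\Pi,\qquad\ell=\eps(Z-\zeta)/\pi^0=o(\eps).
\]
By \eqref{eq:second} and the second identity in \eqref{eq:pt1},
\[
(\pi^0)^2-|\pi|^2=(m_*+\Ly)^2-2\eps m_*\gamma_0(\Pi^0-z'\cdot\Pi)+o(\eps)=m_*^2+o(\eps).
\]
By \eqref{eq:Zdot}, \eqref{eq:second}, the first identity in \eqref{eq:pt1}, and $y'\to z'$,
\[
\eps(Z-\zeta)'=P-Hy'-\eps(\vartheta+\zeta')+o(\eps)=\pi-\pi^0y'+o(\eps).
\]
Since $(\pi^0)'$ is bounded, these two relations give
\[
(y+\ell)'=\pi/\pi^0+o(\eps)=V(\pi)+o(\eps).
\]
Finally, Corollary~\ref{cor:mod} and \eqref{eq:Pi} give
\[
\pi'=q(\cE+y'\times\cB)+\eps\Rad_0+o(\eps).
\]

Lemma~\ref{lem:ode} applies with $k=\eps\Rad_0$ and $\delta=o(\eps)$. By Theorem~\ref{thm:one}, $\Rad_0=\Rad(\tau,\tilde y,\tilde\pi)+O(\eps)$. So $(\tilde y,\tilde\pi)$ solves \eqref{eq:LL} up to $o(\eps)$, and its initial value is $(\eps Y(0),P(0))+o(\eps)$. Gronwall's inequality gives $\tilde y=z_\eps+o(\eps)$. Since $y=\tilde y+o(\eps)$, this is \eqref{eq:res3}.\qed

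\begin{remark}\label{rem:opt}
Far from the particle, $F_0$ is the field of the initial uniform motion. Hence $f_0(\tau)\ne0$ whenever $z'(\tau)\ne z'(0)$. At such times $\Ly$ is exactly of order $\eps$, by \eqref{eq:second}.
\end{remark}

\appendix

\section{Proof of Proposition~\ref{prop:point}}\label{app:point}

We use Dirac's method of a thin tube around the world line \cite{Dirac}. Continue $z$ smoothly beyond $T$ with $\sup|z'|<1$, and let $F_{\rm adv}$ be the advanced field. We take one classical fact from \cite{Dirac}; see also \cite{Spohn}. The field $\frac12(F_0-F_{\rm adv})$ extends continuously to the world line, and its value $F_R(\tau)=(E_R,B_R)$ there satisfies
\begin{equation}\label{eq:Dirac}
q(E_R+z'\times B_R)=\Rad_0 ,
\end{equation}
which is the force \eqref{eq:ALD}.

\paragraph{Expansion near the world line.}
Write $\xi=z(\tau)+\lambda\nu$ with $|\nu|=1$, and allow $\lambda$ to have either sign. Consider the equation
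\[
\varsigma=|k|,\qquad k:=\nu+\varsigma\int_0^1z'(\tau-\lambda\varsigma s)\dd s .
\]
Since $\sup|z'|<1$, for small $|\lambda|$ it has a unique positive solution $\varsigma$, which is smooth in $(\tau,\lambda,\nu)$. As $\xi-z(\tau-\lambda\varsigma)=\lambda k$, the time $\tau-\lambda\varsigma$ is the retarded time if $\lambda>0$ and the advanced time if $\lambda<0$.

With $z'$ evaluated at this time, the expression
\[
\frac{q\,(1,z')}{4\pi\lambda\,(\varsigma-k\cdot z')}
\]
is the retarded potential for $\lambda>0$, and minus the advanced potential for $\lambda<0$. Differentiating, we find a smooth function $\Psi$ such that, at the point $z+\lambda\nu$ with $\lambda>0$,
\[
F_0=\lambda^{-2}\Psi(\tau,\lambda,\nu),\qquad F_{\rm adv}=-\lambda^{-2}\Psi(\tau,-\lambda,-\nu).
\]
Taylor's formula for the half sum and the half difference gives
\begin{equation}\label{eq:exp}
F_0=\lambda^{-2}S_0(\tau,\nu)+\lambda^{-1}S_1(\tau,\nu)+S_2(\tau,\nu)+F_R(\tau)+O(\lambda),
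\end{equation}
where $S_0$ and $S_2$ are odd in $\nu$, and $S_1$ is even.

The leading term depends on the world line only through $z'(\tau)$, so it equals $\cC_0$. Thus $f_0=O(\lambda^{-1})$ near the charge. Also $F_0$ and $f_0$ are smooth off the world line, and $O(\lambda^{-2})$ at infinity. Hence $f_0\in C([0,T];L^2)$. We have $f_0(0)=0$ because the motion is uniform for $\tau\le0$.

\paragraph{Energy and momentum.}
Let $\mathcal T=(\frac12|F_0|^2,E_0\times B_0)$. Let $\mathcal J$ be its flux in the coordinates $x=\xi-z(\tau)$, so that $\partial_\tau\mathcal T+\dv\mathcal J=0$ for $x\neq0$. Both are quadratic in $F_0$. By \eqref{eq:exp}, each has an expansion
\[
\lambda^{-4}(\text{even})+\lambda^{-3}(\text{odd})+\lambda^{-2}(\text{even})+(\text{cross term of $\cC_0$ and $F_R$})+O(\lambda^{-1}).
\]
Therefore
\begin{equation}\label{eq:fp}
\int_{|x|>\lambda}\mathcal T\dd x=\lambda^{-1}c_1(\tau)+\hat\Pi(\tau)+O(\lambda).
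\end{equation}
Here the first term is the contribution of $\cC_0$ alone, and $\hat\Pi$ is the principal value integral of the rest.

The $\tau$-derivative of the left side of \eqref{eq:fp} is $\int_{|x|=\lambda}\mathcal J\cdot\nu$. The even terms do not contribute to this flux. The flux of the cross term is the same as for a charge in uniform motion in the constant field $F_R(\tau)$. By the energy and momentum balance for Maxwell's equations and \eqref{eq:Dirac}, it equals $-(z'\cdot\Rad_0,\Rad_0)$. So
\[
\int_{|x|=\lambda}\mathcal J\cdot\nu=\lambda^{-1}c_2(\tau)-(z'\cdot\Rad_0,\Rad_0)+O(\lambda).
\]
We integrate in $\tau$ and compare the terms of order $\lambda^0$. As $\hat\Pi(0)=0$, we obtain $\hat\Pi=(\Pi^0,\Pi)$.

\paragraph{The first identity in \eqref{eq:pt1}.}
Let $\mathcal J^0=E_0\times B_0-\frac12|F_0|^2z'$ be the energy flux. For $\lambda<r$,
\[
\frac{\mathrm d}{\mathrm d\tau}\int_{|x|>\lambda}\psi_r\,\tfrac12|F_0|^2\dd x=\int_{|x|>\lambda}\mathcal J^0\dd x-\vartheta+\int_{|x|=\lambda}x\,(\mathcal J^0\cdot\nu).
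\]
The integral on the left is $\zeta+O(\lambda)$, because $\psi_r|\cC_0|^2$ is odd. By \eqref{eq:fp}, the first integral on the right is $\lambda^{-1}c_3(\tau)+\Pi-\Pi^0z'+O(\lambda)$. The last integral is $\lambda^{-1}c_4(\tau)+O(\lambda)$, since the term of order $\lambda^{-3}$ in $\mathcal J^0$ is odd. We again integrate in $\tau$ and compare the terms of order $\lambda^0$. This gives the identity, and it shows that $\zeta\in C^1$.

\paragraph{The second identity in \eqref{eq:pt1}.}
Put $v=z'$ and $E_C=qK_v$. Insert $F_0=\cC_0+f_0$ into the definition of $\hat\Pi$. The terms containing $\cC_0$ and $f_0^B$ cancel, and we find
\[
\Pi^0-v\cdot\Pi=\gamma_0^{-1}\cQ_v(f_0)+\lim_{\lambda\to0}\int_{|x|>\lambda}f_0^E\cdot\big(E_C+v\times(v\times E_C)\big)\dd x .
\]
The vector in brackets is the gradient of the even function $-q/(4\pi\gamma_0|\Lambda x|)$. Also $\dv f_0^E=0$ for $x\ne0$. So the integral reduces to a boundary term on $|x|=\lambda$. This term is $O(\lambda)$, because $S_1$ is even and $\nu$ is odd.\qed

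\section{Proof of Proposition~\ref{prop:ass}}\label{app:ass}

We use trial states $U=(u,\chi,u)$, where $u,\chi\in C_c^\infty$, $u\ne0$, and $\chi=1$ on the support of $u$.

\paragraph{Part (i).}
The energy of a trial state does not depend on $h$. So $m(N_1)<\mu N_1$ for $N_1=n(U)$ and all large $h$. The function $m(s)/s$ is continuous, and $\liminf_{s\downarrow0}m(s)/s\ge\mu$ by \eqref{eq:weak}. Neither fact uses Assumption~\ref{ass:A}. Hence $m(s)/s$ has a smallest minimum point $N$ in $(0,N_1]$, and this $N$ satisfies Assumption~\ref{ass:A}. Similar uses of the energy per unit charge or mass are made in \cite{BeFo,FrL}.

\paragraph{Part (ii): binding.}
We write $m_g$ to show the dependence on $g$. Let $U_\lambda=U(\cdot/\lambda)$. For a trial state,
\[
\frac{I_0(U_\lambda)}{n(U_\lambda)}\to1+\frac{\|\chi\|_2^2}{2\|u\|_2^2}\qquad(\lambda\to\infty).
\]
The limit is less than $\mu$ if $u$ is multiplied by a large constant. So $m_0(N)<\mu N$ for all large $N$. Fix such an $N$. Since $m_g(N)\to m_0(N)$ as $g\to0$, there is $\mu_1<\mu$ such that $m_g(N)<\mu_1N$ for all small $g\ge0$.

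Let $0<s<N$. If $m_g(s)\ge\mu_1s$, there is nothing to prove. Otherwise, consider any $U$ with $n(U)=s$ and $I(U)<\mu_1s$. By \eqref{eq:weak},
\[
\mathcal K:=\tfrac12\|\nabla u\|_2^2+\tfrac12\|\nabla\chi\|_2^2\ge c .
\]
Hence $s\ge c/\mu$, and $\lambda:=(N/s)^{1/3}\le C$. Also $\cD(uw)\le C$. These constants are independent of $s$ and $g$. For small $g$ we get
\[
\frac sN\,m_g(N)\le\lambda^{-3}I(U_\lambda)=I(U)-(1-\lambda^{-2})\big(\mathcal K-\lambda^2g^2\cD(uw)\big)\le I(U)-\tfrac c2(1-\lambda^{-2}).
\]
Taking the infimum over $U$ proves Assumption~\ref{ass:A} for all small $g$, including $g=0$.

\paragraph{Part (ii): the case $g=0$.}
A ground state satisfies, with $\Phi=(-\Delta)^{-1}(uw)$ and a multiplier $\omega$,
\begin{equation}\label{eq:EL}
\begin{gathered}
w=(\omega-g^2\Phi)u,\qquad-\Delta\chi+\chi=h^2(1-\chi)u^2,\\
-\Delta u+\big(1+h^2(1-\chi)^2\big)u=(\omega-g^2\Phi)^2u .
\end{gathered}
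\end{equation}
Let $g=0$. By elliptic regularity and the maximum principle, $u$ and $\chi$ lie in every $H^k$, with $u>0$ and $0<\chi<1$. Pairing the last equation with $u$ gives $m_0(N)=\omega N+\frac12\|\chi\|_{H^1}^2$. So $0<\omega<\mu$.

The linearization of \eqref{eq:EL} in $(u,\chi)$ is
\[
\mathcal L=\begin{pmatrix}-\Delta+1+h^2(1-\chi)^2-\omega^2&-\beta\\-\beta&-\Delta+1+h^2u^2\end{pmatrix},\qquad\beta=2h^2(1-\chi)u>0 .
\]
Since $\omega<\mu$, it is a Fredholm operator from $H^1$ to $H^{-1}$.

We have $(1-\chi)^2u^2=u^2-(2\chi-\chi^2)u^2$, and $2\chi-\chi^2$ is increasing on $[0,1]$. So the symmetric decreasing rearrangement $(u^*,\chi^*,\omega u^*)$ is again a ground state, and $\|\nabla u^*\|_2=\|\nabla u\|_2$. The pair $\Xi=-\partial_1(u^*,\chi^*)$ is nonnegative in $\{x_1>0\}$ and solves the system linearized at $(u^*,\chi^*)$. By the strong maximum principle, both components are positive there. Thus $\nabla u^*$ vanishes only at the origin.

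By the theorem of Brothers and Ziemer \cite{BZ}, equality of the Dirichlet integrals forces $u$ to be a translate of $u^*$ when the critical set of $u^*$ has measure zero. Since $u$ determines $\chi$ through \eqref{eq:EL}, we may assume $(u,\chi)=(u^*,\chi^*)$.

For pairs $\varphi=(\varphi_1,\varphi_2)$ of test functions on $\{x_1>0\}$, the equation $\mathcal L\Xi=0$ gives
\[
\langle\mathcal L\varphi,\varphi\rangle=\sum_{i=1,2}\int\Xi_i^2\Big|\nabla\frac{\varphi_i}{\Xi_i}\Big|^2\dd x+\int\beta\,\Xi_1\Xi_2\Big(\frac{\varphi_1}{\Xi_1}-\frac{\varphi_2}{\Xi_2}\Big)^2\dd x .
\]
By Fatou's lemma this holds with ``$\ge$'' on $H_0^1(\{x_1>0\})$. So every element of $\ker\mathcal L$ that is odd in $x_1$ is a multiple of $\Xi$. By the Fredholm property,
\begin{equation}\label{eq:odd}
\|\varphi\|_{H^1}\le C\|\mathcal L\varphi\|_{H^{-1}}\qquad\text{if $\varphi$ is odd in $x_1$ and }\langle\varphi_1,\partial_1u\rangle=0 .
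\end{equation}

\paragraph{Part (ii): evenness.}
Let $U_k$ be ground states for couplings $g_k\to0$. It suffices to show that some subsequence consists of states that are even about a point.

The $U_k$ form a minimizing sequence for $m_0(N)$. By Proposition~\ref{prop:comp}, we may assume that they converge in $X$ to a radial ground state $U$ as above. The potentials $\Phi_k$ are bounded in $L^\infty$ by Hardy's inequality, so $\omega_k\to\omega$. After a further translation in $x_1$, tending to zero, we have $\langle u_k,\partial_1u\rangle=0$.

Let a check denote reflection in $x_1$, and put $\varphi_k=(u_k-\check u_k,\chi_k-\check\chi_k)$. This pair satisfies the conditions in \eqref{eq:odd}. From
\[
(-\Delta+g_k^2u_k^2)(\Phi_k-\check\Phi_k)=(\omega_k-g_k^2\check\Phi_k)(u_k^2-\check u_k^2)
\]
we get $\|\Phi_k-\check\Phi_k\|_6\le C\|\varphi_k\|_{H^1}$.

Now subtract from \eqref{eq:EL} its reflection. The local nonlinearities are polynomials of degree at most three, and both $U_k$ and $\check U_k$ converge to $U$. Hence $\|\mathcal L\varphi_k\|_{H^{-1}}\le o(1)\|\varphi_k\|_{H^1}$. By \eqref{eq:odd}, $\varphi_k=0$ for large $k$. Then $\Phi_k$ and $w_k$ are even in $x_1$ as well.

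The same argument applies to $x_2$ and $x_3$. So $U_k$ is symmetric in three orthogonal planes, and is therefore even about their common point.\qed

\end{document}
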